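\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\title[The Calder\'on problem for quasilinear equations]{Global uniqueness in the Calder\'on problem for quasilinear equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
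We study the inverse boundary value problem for
\[
\dive\A(x,\nabla u)=0
\]
in a bounded, smooth, simply connected planar domain. The law $\A$ satisfies the usual ellipticity conditions of $p$-Laplace type, $1<p<\infty$. It is Lipschitz in $x$ and continuously differentiable in the gradient away from zero. We prove that the Dirichlet-to-Neumann map determines $\A$ up to a change of variables fixing the boundary. No analyticity, homogeneity, isotropy or variational structure is assumed. For this class of equations, this settles the planar case of a problem of Hervas and Sun. In particular, a scalar conductivity $\gamma(x,\nabla u)$ is determined uniquely. We also show that uniqueness fails if only boundary values below a fixed amplitude are used. The proof compares the maps formed by a solution and its conjugate in the two media, and applies a Liouville theorem in which the variable is the boundary value.
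\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the Calder\'on problem for nonlinear media in two dimensions. The problem, posed in \cite{Cal} for Ohm's law, asks whether the relation between electric field and current inside a body can be found from voltages and currents measured on its surface.

For linear laws in the plane the answer is known. Scalar conductivities are determined by the boundary data, by Nachman \cite{Nac} and, without any smoothness, by Astala and P\"aiv\"arinta \cite{AP}. Symmetric matrix conductivities are determined up to a change of variables, by Sylvester \cite{Syl}, Nachman \cite{Nac}, and Astala, Lassas and P\"aiv\"arinta \cite{ALP}. Much less is known when the current depends nonlinearly on the field.

Let $\Omega\subset\R^2$ be a bounded simply connected domain with smooth boundary. We consider
\begin{equation}\label{eq:main}
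\dive\A(x,\nabla u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega.
\end{equation}
Fix $1<p<\infty$ and $\mu\geq0$, and put $\omega(t)=(\mu+t)^{p-2}$. We call a continuous map $\A\colon\ol\Omega\times\R^2\to\R^2$ an \emph{admissible law} if $\A(x,0)=0$, the derivative $D_\xi\A$ exists and is continuous on $\ol\Omega\times(\R^2\setminus\{0\})$, and there is $\kappa\geq1$ such that
\begin{gather}
D_\xi\A(x,\xi)\eta\cdot\eta\geq\kappa^{-1}\omega(|\xi|)|\eta|^2,\qquad \|D_\xi\A(x,\xi)\|\leq\kappa\,\omega(|\xi|),\label{eq:ell}\\
|\A(x,\xi)-\A(y,\xi)|\leq\kappa\,|x-y|\,\omega(|\xi|)|\xi|\label{eq:lip}
\end{gather}
for all $x,y,\eta$ and all $\xi\neq0$. The matrix $D_\xi\A$ need not be symmetric. For $p=2$ these are uniformly elliptic laws. For $\mu=0$ the class contains the weighted and the anisotropic $p$-Laplacians with Lipschitz coefficients.

By strict monotonicity, \eqref{eq:main} has a unique weak solution $u^f\in W^{1,p}(\Omega)$. The Dirichlet-to-Neumann (DN) map is given by
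\[
\langle\Lambda_\A f,g\rangle=\int_\Omega\A(x,\nabla u^f)\cdot\nabla g\,dx,\qquad f,g\in C^\infty(\ol\Omega).
\]
A sense-preserving diffeomorphism $F$ transforms $\A$ into the law
\[
(F_*\A)(F(x),\xi)=\frac{DF(x)\,\A\big(x,DF(x)^T\xi\big)}{\det DF(x)}.
\]
If $F$ maps $\ol\Omega$ onto itself and fixes each boundary point, then $\Lambda_{F_*\A}=\Lambda_\A$. The question is whether this is the only ambiguity.

For equations of the form $\dive(A(x,u)\nabla u)=0$, the corresponding question in the plane was answered by Sun and Uhlmann \cite{SU}, using the linearization method of Isakov \cite{Isa}. Dependence on the gradient was taken up by Hervas and Sun \cite{HS}, who obtained partial results, and the general statement is among the conjectures collected by Sun \cite{Sun}. The difficulty is easy to describe. Linearizing at a boundary value $f$ and applying the linear theory gives a change of variables $F_f$. One has to show that it does not depend on $f$.

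Much of the later work expands the DN map at small data; see Kang and Nakamura \cite{KN}, C\^arstea, Feizmohammadi, Kian, Krupchyk and Uhlmann \cite{CFKKU} in dimensions three and higher, and Liimatainen and Wu \cite{LW} in the plane. The last two papers treat scalar conductivities, which may also depend on $u$. Such expansions recover Taylor coefficients, so they identify the law itself under an analyticity assumption. For the weighted $p$-Laplacian the problem was introduced by Salo and Zhong \cite{SZ}. Guo, Kar and Salo \cite{GKS} proved uniqueness in the plane for Lipschitz weights that are pointwise ordered. C\^arstea and Feizmohammadi \cite{CF} removed the ordering for smooth weights, by linearizing at a solution without critical points. We know of no earlier result that recovers a general law $\A(x,\xi)$.

Our main theorem answers the question for all admissible laws.

\begin{theorem}\label{thm:main}
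Let $\A_1$ and $\A_2$ be admissible laws on $\Omega$ with $\Lambda_{\A_1}=\Lambda_{\A_2}$. Then, for some $\alpha>0$, there is a $C^{1,\alpha}$ diffeomorphism $F\colon\ol\Omega\to\ol\Omega$, equal to the identity on $\partial\Omega$, such that
\[
\A_2=F_*\A_1\quad\text{on }\ol\Omega\times\R^2.
\]
If both laws are smooth on $\ol\Omega\times(\R^2\setminus\{0\})$, then $F$ is smooth.
\end{theorem}

Two special cases are worth stating.

\begin{corollary}\label{cor:special}
Let $\A_1$ and $\A_2$ be admissible laws with the same DN map.
\begin{itemize}
\item[(i)] If $\A_j(x,\xi)=\gamma_j(x,\xi)\xi$ with scalar $\gamma_j$, then $\gamma_1(x,\xi)=\gamma_2(x,\xi)$ for all $x$ and all $\xi\neq0$. In particular, a positive Lipschitz weight $\sigma$ on $\ol\Omega$ is determined by the DN map of $\dive(\sigma|\nabla u|^{p-2}\nabla u)=0$.
\item[(ii)] If $p\neq2$ and $\A_j=\sqrt{\det g_j}\,|\xi|_{g_j}^{p-2}g_j^{-1}\xi$ for Lipschitz Riemannian metrics $g_j$, then $g_1=F^*g_2$ for a diffeomorphism $F$ fixing the boundary.
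\end{itemize}
\end{corollary}

The proof of Theorem \ref{thm:main} uses boundary values of every size. Our second result shows that this cannot be avoided. In particular, no expansion at small data can prove Theorem \ref{thm:main}.

\begin{theorem}\label{thm:example}
For every $L>0$ there is a smooth law $\A=\nabla_\xi W$, admissible with $p=2$, such that:
\begin{itemize}
\item[(i)] $\Lambda_\A f$ is the normal derivative of the harmonic extension of $f$ whenever $\sup_{\partial\Omega}|f|\leq L$;
\item[(ii)] $D_\xi^2\A(x,0)\neq0$ for some $x\in\Omega$. Thus $\A$ is not obtained from the Laplacian by a change of variables, even for small $\xi$.
\end{itemize}
\end{theorem}

We start from the method by which Guo and Kar \cite{GK} prove quantitative unique continuation for $p$-Laplace type equations. They regard the complex gradient of a solution, and also the map formed by a solution and its conjugate, as solutions of Beltrami equations whose coefficients depend on the solution. The resulting factorizations have bounds that depend only on the size of those coefficients. These tools go back to Bers and Nirenberg \cite{BN} and to Bojarski \cite{Boj}.

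We apply both factorizations in the unit disc to the solutions $u_j^a$ with boundary values $a\cdot x$, $a\in\R^2\setminus\{0\}$. If $v_j^a$ is the conjugate function, then $\Phi_j^a=(u_j^a,v_j^a)$ is a diffeomorphism, with bounds that are uniform in $a$ after rescaling. The maps $\Phi_1^a$ and $\Phi_2^a$ agree on the boundary, so for a fixed point $x$ we can define
\[
Y(a)=(\Phi_2^a)^{-1}\big(\Phi_1^a(x)\big).
\]
The new step is to study $Y$ as a function of $a$. The linear theory implies that its Jacobian has one sign and controls its derivative. Since $Y$ is bounded, a Liouville theorem shows that it is constant. Its value is $F(x)$. We need neither a second linearization nor any regularity of $F_f$ in $f$.

The gradient bounds are proved in Section \ref{sec:grad}. Section \ref{sec:lin} gives the linear uniqueness theorem in the nonsymmetric form that we need. Theorem \ref{thm:main} and Corollary \ref{cor:special} are proved in Section \ref{sec:nonlin}, and Theorem \ref{thm:example} in Section \ref{sec:ex}. Section \ref{sec:rem} lists what remains open. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $p$ and $\kappa$.

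\section{Gradient bounds for weak solutions}\label{sec:grad}

We identify $\R^2$ with $\CC$, write $\D$ for the unit disc, and set $\ell_a(x)=a\cdot x$. A Riemann map extends to a smooth diffeomorphism $\ol\Omega\to\ol\D$. It preserves admissibility, with a new $\kappa$, and it preserves equality of DN maps. So in proving Theorem \ref{thm:main} we may take $\Omega=\D$.

Standard facts about quasiconformal and quasiregular maps are taken from \cite{AIM}. We write $T$ for the Cauchy transform and $S$ for the Beurling transform, so that $\bar\partial T=I$ and $\partial T=S$. The first lemma is the classical representation theorem \cite{BN,Boj}, with the proof used in \cite[Theorem 3.1]{GK}.

\begin{lemma}\label{lem:rep}
Let $D$ be a disc or the plane, and let $B\subset D$ be a disc. Suppose that $G\in W^{1,2}_{loc}(D)$ is continuous and
\[
|\bar\partial G|\leq\big(k_0|\partial G|+C_0|G|\big)1_B\quad\text{a.e.},
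\]
where $k_0<1$. Then $G=e^{\varpi}\,h\circ\phi$, where $\phi\colon D\to D$ is a quasiconformal homeomorphism, $h$ is holomorphic, and $\varpi$ is continuous on $\CC$ and bounded in terms of $k_0$, $C_0$ and the radius of $B$.
\end{lemma}

\begin{proof}
Write $\bar\partial G=o_1\partial G+o_2G$ with measurable $|o_1|\leq k_01_B$ and $|o_2|\leq C_01_B$. Choose $r>2$ with $k_0\|S\|_{L^r\to L^r}<1$. Then $g=(I-o_1S)^{-1}o_2$ belongs to $L^r$ and vanishes outside $B$, so $\varpi=Tg$ is bounded and continuous. The function $H=Ge^{-\varpi}$ satisfies $\bar\partial H=o_1\partial H$, and the Sto\"ilow factorization applies to it.
\end{proof}

In particular, suppose that $D$ is a disc and that $G$ is continuous on $\ol D$ with no zeros on $\partial D$. Then the number of zeros of $G$ is at most its winding number along $\partial D$.

\begin{lemma}\label{lem:nondiv}
Let $\mathcal Lu=\tr(ED^2u)+V\cdot\nabla u$, where $E$ is symmetric, $E$ and $V$ are measurable, $\kappa^{-1}I\leq E\leq\kappa I$ and $|V|\leq2\kappa$. There is $r=r(\kappa)>2$ such that, for each $f\in C^2(\ol\D)$, the problem $\mathcal Lu=0$, $u|_{\partial\D}=f$ has a unique solution in $W^{2,r}(\D)$, and
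\begin{equation}\label{eq:W2r}
\|u\|_{W^{2,r}(\D)}\leq C\|f\|_{C^2(\ol\D)}.
\end{equation}
If $f=\ell_e$ with $|e|=1$, then $|\nabla u|\geq c$ on $\ol\D$.
\end{lemma}

\begin{proof}
The first part is classical \cite{Cam}, and we recall the reason. In the Hilbert--Schmidt norm,
\[
\Big|I-\frac{\tr E}{|E|^2}E\Big|^2\leq1-\kappa^{-2}.
\]
For the Dirichlet Laplacian in $\D$, the operator $D^2\Delta^{-1}$ has norm at most $1$ on $L^2$, by the Miranda--Talenti inequality. By interpolation, its norm on $L^r$ is at most $1+o(1)$ as $r\downarrow2$. A Neumann series then shows that $u\mapsto\tr(ED^2u)$ is an isomorphism from $W^{2,r}\cap W^{1,r}_0$ onto $L^r$. The first order term is compact, and $\mathcal L$ obeys the Aleksandrov maximum principle \cite[Theorem 9.1]{GT}. This gives existence and uniqueness. Estimate \eqref{eq:W2r} follows from $\|u\|_\infty\leq\|f\|_\infty$ and interpolation of the first order term.

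For the second part we may assume that $e=(1,0)$. Put
\[
\varphi(t)=1-\frac{\exp(-\lambda t)-\exp(-\lambda)}{\sinh\lambda},\qquad\lambda=2\kappa^2.
\]
This function is increasing and concave, and $\varphi(\pm1)=\pm1$. Hence $\varphi(t)\geq t$ on $[-1,1]$. Since $\varphi''=-\lambda\varphi'$, both $\varphi(x_1)$ and $\varphi(-x_1)$ are supersolutions. Therefore $-\varphi(-x_1)\leq u\leq\varphi(x_1)$, and
\begin{equation}\label{eq:hopf}
\partial_1u(\pm e)\geq\varphi'(1)>0.
\end{equation}
By \eqref{eq:W2r}, $\nabla u$ is uniformly H\"older continuous, so $|\nabla u|\geq c$ near $\pm e$. The tangential derivative of $u$ on $\partial\D$ has modulus $|x_2|$. Thus $|\nabla u|\geq c$ on all of $\partial\D$.

On $\partial\D$ the vector $\nabla u-e$ is normal to the circle. Together with \eqref{eq:hopf}, this shows that $\nabla u$ is never a negative multiple of $e$ there. Hence $G=\partial_1u-i\partial_2u$ has winding number zero along $\partial\D$. Splitting $E$ into its scalar and trace-free parts, we get from the equation
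\[
|\bar\partial G|\leq\frac{\kappa^2-1}{\kappa^2+1}|\partial G|+C|G|.
\]
By Lemma \ref{lem:rep}, $G=e^\varpi h\circ\phi$ with $|\varpi|\leq C$, and $h$ has no zeros. The minimum principle for $h$ gives $|G|\geq e^{-2C}\min_{\partial\D}|G|$ in $\D$.
\end{proof}

We now return to the nonlinear equation. The absence of critical points for boundary values of this kind is a familiar phenomenon; see \cite{AM,AS}. What we need is that the bounds do not depend on $|a|$.

\begin{proposition}\label{prop:grad}
Let $\A$ be admissible on $\D$. There are $\varepsilon_0,\alpha>0$, depending only on $\kappa$, such that if $a\neq0$ and $\|f-\ell_a\|_{C^2(\ol\D)}\leq\varepsilon_0|a|$, then
\begin{equation}\label{eq:grad}
\|u^f\|_{C^{1,\alpha}(\ol\D)}\leq C|a|,\qquad|\nabla u^f|\geq c|a|\ \text{ on }\ol\D.
\end{equation}
On this set of boundary values, $f\mapsto u^f$ is continuous from $C^2(\ol\D)$ to $C^1(\ol\D)$.
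\end{proposition}

\begin{proof}
By Lemma \ref{lem:nondiv} and linearity, we can fix $\varepsilon_0,\alpha,c,C$ so that \eqref{eq:grad} holds for the solution of $\mathcal Lu=0$, $u|_{\partial\D}=f$, for every operator $\mathcal L$ in that lemma.

Suppose first that $\A$ is $C^1$ in $(x,\xi)$ for $\xi\neq0$. Take a continuous function $0\leq\eta(\xi)\leq1$ that vanishes near $0$ and equals $1$ for $|\xi|\geq c|a|$. Set
\[
E(x,\xi)=\eta\,\frac{D_\xi\A+(D_\xi\A)^T}{2\omega(|\xi|)}+(1-\eta)I,\qquad
V(x,\xi)=\eta\,\frac{\dive_x\A}{\omega(|\xi|)|\xi|^2}\,\xi.
\]
For $w\in C^1(\ol\D)$, let $\mathcal Tw$ solve the linear problem with coefficients $E(x,\nabla w)$, $V(x,\nabla w)$ and boundary value $f$. By \eqref{eq:W2r}, the range of $\mathcal T$ is relatively compact in $C^1(\ol\D)$. If $w_n\to w$ in $C^1$, the coefficients converge uniformly, so every weak $W^{2,r}$ limit of $\mathcal Tw_n$ equals $\mathcal Tw$. Thus $\mathcal T$ is continuous, and Schauder's theorem gives a fixed point $u$. It satisfies \eqref{eq:grad}, so $\eta(\nabla u)=1$. By the chain rule $\dive\A(x,\nabla u)=0$, that is, $u=u^f$.

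In general, replace $\A(x,\xi)$ by $\int\A((1-\delta)x+\delta y,\xi)\rho(y)\,dy$, where $\rho\in C_0^\infty(\D)$ is a probability density. This preserves \eqref{eq:ell} and \eqref{eq:lip}. Along a sequence $\delta\to0$ the solutions converge in $C^1(\ol\D)$ to a weak solution of \eqref{eq:main}, which proves \eqref{eq:grad}. Continuity in $f$ follows from \eqref{eq:grad}, compactness and uniqueness.
\end{proof}

\section{Uniqueness I: linear laws}\label{sec:lin}

Let $\J(\xi_1,\xi_2)=(-\xi_2,\xi_1)$. In a simply connected domain, $u$ solves $\dive\A(x,\nabla u)=0$ if and only if it has a conjugate function $v$, that is,
\begin{equation}\label{eq:conj}
\nabla v=\J\A(x,\nabla u).
\end{equation}
We then call $(u,v)=u+iv$ an \emph{$\A$-pair}. The tangential derivative of $v$ on the boundary is the normal component of $\A(x,\nabla u)$. So the DN map determines the boundary values of $v$, up to a constant, from those of $u$. Moreover,
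\begin{equation}\label{eq:J}
DF^T\J\,DF=(\det DF)\,\J,
\end{equation}
so $X$ is an $F_*\A$-pair if and only if $X\circ F$ is an $\A$-pair.

In this section the law is linear, $\A(x,\xi)=A(x)\xi$, with $A$ bounded and uniformly elliptic. Pairs are taken in $W^{1,2}_{loc}$, and the last statement holds for quasiconformal $F$ as well. The Jacobian of an $A$-pair is $A\nabla u\cdot\nabla u$. Hence every $A$-pair is $K$-quasiregular, with $K$ depending only on the ellipticity bounds.

\begin{theorem}\label{thm:lin}
Let $A_1,A_2$ be continuous real matrix functions on $\ol\D$ with positive definite symmetric parts, and suppose that $\Lambda_{A_1}=\Lambda_{A_2}$. Then $A_2=F_*A_1$ for a quasiconformal map $F$ of the plane that is the identity outside $\D$.
\end{theorem}

For symmetric matrices this is contained in \cite{ALP}, and that case suffices for laws of the form $\nabla_\xi W$. In general the Beltrami coefficient below is complex, whereas it is real in \cite{AP,ALP}. The argument in this section is that of \cite{AP,ALP}. We give it in full to show that a complex coefficient causes no difficulty.

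\subsection{Auxiliary results}
Let $\nu\colon\CC\to\CC$ be continuous at almost every point and supported in a disc $B$, with $\|\nu\|_\infty<1$. Consider the real-linear equation
\begin{equation}\label{eq:belt}
\bar\partial X=\nu\,\ol{\partial X},\qquad X\in W^{1,2}_{loc}(\CC).
\end{equation}
Write $e_k(\zeta)=\exp(i(k\zeta+\bar k\bar\zeta))$, so that $|e_k|=1$.

\begin{lemma}\label{lem:cgo}
For $k,\lambda\in\CC$ there is exactly one solution of \eqref{eq:belt} with
\[
X_{k,\lambda}(\zeta)=e^{ik\zeta}\big(\lambda+O(1/\zeta)\big)\quad\text{as }\zeta\to\infty.
\]
It has the form $X_{k,\lambda}=\lambda P(\cdot,k)+\bar\lambda Q(\cdot,k)$, where $P$ and $Q$ are smooth in $k$ and $|Q|<|P|$. There is a smooth function $\tau(k)$ such that $U^\pm=P\pm\ol Q$ satisfy
\begin{equation}\label{eq:dbar}
2\,\partial_{\bar k}U^\pm=\pm\ol{\tau}\,\ol{U^\pm}.
\end{equation}
\end{lemma}

\begin{proof}
The function $X=e^{ik\zeta}m$ solves \eqref{eq:belt} if and only if
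\[
\bar\partial m=\nu e_{-k}\ol{(\partial m+ikm)}.
\]
By Lemma \ref{lem:rep} and Liouville's theorem, a bounded solution $m$ is a constant multiple of $e^\varpi$ with $\varpi$ bounded. So if $m\to\lambda$ at infinity, then $m\equiv0$ when $\lambda=0$, and $m$ has no zeros when $\lambda\neq0$. This proves uniqueness.

For existence we look for $m=\lambda+Tg$ with $g\in L^r(B)$, where $r>2$ is close to $2$. The equation becomes
\[
g-\nu e_{-k}\ol{(Sg+ikTg)}=\nu e_{-k}\,\ol{ik\lambda}.
\]
The real-linear operator on the left is the sum of an invertible and a compact operator on $L^r(B)$. It is injective by the first paragraph, hence invertible, and it depends smoothly on $k$. Thus $g$ exists, is smooth in $k$, and is real-linear in $\lambda$. This gives $P$ and $Q$. Since $X_{k,\lambda}$ has no zeros for $\lambda\neq0$, we have $|P|\neq|Q|$ everywhere. As $\zeta\to\infty$ we have $e^{-ik\zeta}P\to1$ and $e^{-ik\zeta}Q\to0$. Hence $|Q|<|P|$.

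Write $k=k_1+ik_2$ and $m=\lambda+d(\lambda)/\zeta+O(\zeta^{-2})$. The coefficient $d$ is real-linear in $\lambda$, so $id(\lambda)-d(i\lambda)=\tau(k)\bar\lambda$ for a smooth function $\tau$. Now
\[
\partial_{k_1}X_{k,\lambda}+\partial_{k_2}X_{k,i\lambda}=e^{ik\zeta}\big(id(\lambda)-d(i\lambda)+O(1/\zeta)\big).
\]
The left side solves \eqref{eq:belt}, so it equals $X_{k,\tau\bar\lambda}$. Comparing the coefficients of $\lambda$ and $\bar\lambda$ gives $2\partial_{\bar k}P=\bar\tau Q$ and $2\partial_kQ=\tau P$, and \eqref{eq:dbar} follows.
\end{proof}

The function $e^{-ik\zeta}P$ is continuous and has no zeros on $(\CC\cup\{\infty\})\times\CC$. It equals $1$ when $\zeta=\infty$ or $k=0$. Let $\log P$ be $ik\zeta$ plus the continuous logarithm of this function that vanishes there. With $\Log$ the principal branch, put
\[
\delta^\pm=\log P+\Log(1\pm\ol Q/P).
\]
Then $\exp\delta^\pm=U^\pm$, $\delta^\pm(\zeta,0)=0$, and
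\begin{equation}\label{eq:delta}
2\,\partial_{\bar k}\delta^\pm=\pm\bar\tau\exp(-2i\im\delta^\pm),\qquad
\delta^\pm(\zeta,k)-ik\zeta\to0\ \text{ as }\zeta\to\infty.
\end{equation}

\begin{lemma}\label{lem:asym}
For each $\zeta$ we have $\delta^\pm(\zeta,k)=ik\zeta+o(|k|)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
For $k\neq0$ and $|\lambda|=1$, define $\chi=\chi_{k,\lambda}$ by $ik\chi=\log P+\Log(1+\bar\lambda^2Q/P)$. Then $X_{k,\lambda}=\lambda e^{ik\chi}$. For given $\zeta$ and $k$ we can choose $\lambda$ with $\bar\lambda^2Q=\pm\ol Q$, and then $\delta^\pm(\zeta,k)=ik\chi_{k,\lambda}(\zeta)$. So it suffices to show that $\chi_n=\chi_{k_n,\lambda_n}$ tends to the identity whenever $k_n\to\infty$ and $|\lambda_n|=1$. We may pass to subsequences.

By \eqref{eq:belt},
\[
\bar\partial\chi=-\frac{\ol{k\lambda}}{k\lambda}\,\nu\,(e_{-k}\circ\chi)\,\ol{\partial\chi},\qquad\chi(\zeta)=\zeta+O(1/\zeta).
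\]
Hence the $\chi_n$ are uniformly quasiconformal homeomorphisms, conformal outside $B$. Their inverses $\psi_n$ are the principal solutions of
\[
\bar\partial\psi_n=\nu_ne_{-k_n}\partial\psi_n,\qquad\nu_n=\frac{\ol{k_n\lambda_n}}{k_n\lambda_n}\,\nu\circ\psi_n.
\]
We may assume that $\lambda_n$ and $k_n/|k_n|$ converge, and that $\psi_n$ converges locally uniformly to a quasiconformal map $\psi=\zeta+O(1/\zeta)$. The $\nu_n$ are supported in a fixed disc. They converge almost everywhere, because $\psi^{-1}$ preserves null sets.

Expand $\bar\partial\psi_n=\sum_{j\geq0}(\nu_ne_{-k_n}S)^j(\nu_ne_{-k_n})$. The series converges in $L^2$, uniformly in $n$. With $S_k=e_kSe_{-k}$, its $j$th term equals
\[
e_{-(j+1)k_n}\cdot\big(\nu_nS_{jk_n}\nu_n\cdots\nu_nS_{k_n}\nu_n\big).
\]
The symbol of $S$ is unimodular and homogeneous of degree zero, and the symbol of $S_k$ is a translate of it. So, for $l\geq1$, the operators $S_{lk_n}$ converge strongly on $L^2$ to a multiple of the identity. The function in parentheses therefore converges in $L^2$. By the Riemann--Lebesgue lemma, the $j$th term tends weakly to zero. Hence $\bar\partial\psi=0$, and $\psi$ is the identity.
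\end{proof}

\subsection{Proof of the linear theorem}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Extend $A_j$ by $I$ outside $\D$, and write $A_j=A_j^s+\beta_j\J$ with $A_j^s$ symmetric. The measurable Riemann mapping theorem gives a quasiconformal map $\phi_j=z+O(1/z)$ for which $(\phi_j)_*A_j^s$ is scalar. By \eqref{eq:J}, the matrix $(\phi_j)_*A_j$ acts as multiplication by the complex number
\[
\gamma_j=\big(\sqrt{\det A_j^s}+i\beta_j\big)\circ\phi_j^{-1}.
\]
Thus $X\circ\phi_j$ is an $A_j$-pair if and only if $X$ solves \eqref{eq:belt} with $\nu_j=(1-\gamma_j)/(1+\gamma_j)$. This coefficient satisfies the assumptions made above. We use the index $j$ for the objects attached to it.

Since the DN maps agree, we can replace $X^1_{k,\lambda}\circ\phi_1$ inside $\D$ by an $A_2$-pair with the same boundary values. The result is an $A_2$-pair in the plane, equal to $e^{ik\phi_2(z)}(\lambda+O(1/z))$ near infinity. By uniqueness it is $X^2_{k,\lambda}\circ\phi_2$. Hence
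\[
\delta_1^\pm(\phi_1(z),k)=\delta_2^\pm(\phi_2(z),k)\qquad\text{for }|z|\geq1.
\]
By \eqref{eq:delta} we get $\tau_1=\tau_2$, and by Lemma \ref{lem:asym} we get $\phi_1=\phi_2$ outside $\D$.

Fix a sign, a point $\zeta\in\CC$, and $k_*\neq0$. By the second part of \eqref{eq:delta}, the continuous map $\delta_2^\pm(\cdot,k_*)$ is onto $\CC$. Choose $\zeta'$ with $\delta_2^\pm(\zeta',k_*)=\delta_1^\pm(\zeta,k_*)$. The function
\[
G(k)=\delta_1^\pm(\zeta,k)-\delta_2^\pm(\zeta',k)
\]
vanishes at $0$ and at $k_*$, and $|\partial_{\bar k}G|\leq|\tau_1||G|$. If $\zeta'\neq\zeta$, then by Lemma \ref{lem:asym} it has winding number one along large circles. This contradicts Lemma \ref{lem:rep}. So $\zeta'=\zeta$.

It follows that $U_1^\pm=U_2^\pm$, and hence $X^1_{k,\lambda}=X^2_{k,\lambda}$. A nonconstant quasiregular map has $\partial X\neq0$ almost everywhere, so $\nu_1=\nu_2$. Take $F=\phi_2^{-1}\circ\phi_1$.
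\end{proof}

\section{Uniqueness II: nonlinear laws}\label{sec:nonlin}

\subsection{Auxiliary results}
We begin with the Liouville theorem. Its hypothesis is weaker than quasiregularity in that the distortion may be large where the derivative is small.

\begin{lemma}\label{lem:liou}
Let $Y\colon\R^2\setminus\{0\}\to\R^2$ be a bounded $C^1$ map. Suppose that
\begin{itemize}
\item[(i)] $|a|\,\|DY(a)\|$ is bounded;
\item[(ii)] $\det DY\geq0$ everywhere, or $\det DY\leq0$ everywhere;
\item[(iii)] for each $\varepsilon>0$ there is $c_\varepsilon>0$ such that $|a|^2|\det DY(a)|\geq c_\varepsilon$ whenever $|a|\,\|DY(a)\|\geq\varepsilon$.
\end{itemize}
Then $Y$ is constant.
\end{lemma}

\begin{proof}
Put $Z(t,\theta)=Y(e^{t+i\theta})$ on the cylinder $\R\times(\R/2\pi\mathbb Z)$. Both $Z$ and $DZ$ are bounded. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\int_{t_1}^{t_2}\!\!\int_0^{2\pi}\det DZ\,d\theta\,dt=I(t_2)-I(t_1),\qquad I(t)=\int_0^{2\pi}Z_1\,\partial_\theta Z_2\,d\theta.
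\end{equation}
The function $I$ is bounded, so by (ii) $\det DZ$ is integrable on the cylinder. By (iii), the set $\{\|DZ\|\geq\varepsilon\}$ has finite measure for each $\varepsilon>0$. Since $DZ$ is bounded, it follows that
\[
\int_n^{n+1}\!\!\int_0^{2\pi}\|DZ\|\,d\theta\,dt\to0\qquad\text{as }n\to\pm\infty.
\]
Thus $I(t)\to0$ along a sequence tending to $+\infty$ and along a sequence tending to $-\infty$. Now \eqref{eq:stokes} and (ii) give $\det DZ\equiv0$, and (iii) gives $DZ\equiv0$.
\end{proof}

The injectivity in the next lemma is the Rad\'o--Kneser--Choquet argument; compare \cite{AM,AN}.

\begin{lemma}\label{lem:inj}
Let $\Psi\colon\D\to\R^2$ be $K$-quasiregular. Suppose that its first component is continuous on $\ol\D$ and equals $\ell_e$ on $\partial\D$, where $|e|=1$. Then $\Psi$ extends to an injective continuous map on $\ol\D$, and
\begin{equation}\label{eq:two}
\vartheta(|y-y'|)\leq|\Psi(y)-\Psi(y')|\leq C_K|y-y'|^\beta\qquad\text{for }y\neq y'.
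\end{equation}
Here $C_K,\beta>0$ and the positive nondecreasing function $\vartheta$ depend only on $K$.
\end{lemma}

\begin{proof}
Factor $\Psi=h\circ\phi$, where $h$ is holomorphic and $\phi\colon\D\to\D$ is $K$-quasiconformal with $\phi(0)=0$. By Mori's theorem, $\phi$ and $\phi^{-1}$ are H\"older continuous on $\ol\D$, with bounds depending only on $K$. The harmonic function $U=\re h$ has boundary values $\ell_e\circ\phi^{-1}$. By Privalov's theorem $h$ is H\"older continuous on $\ol\D$, which gives the upper bound.

We show that $h$ is injective on $\ol\D$. Each of the values $\pm1$ is taken by $U$ only once. Let $|t|<1$. Every component of $\{U>t\}$ meets the circle, by the maximum principle, and $\{U>t\}\cap\partial\D$ is an arc. So $\{U>t\}$ is connected, and likewise $\{U<t\}$. Around a critical point at level $t$ these two sets would alternate at least four times, which the Jordan curve theorem excludes.

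Hence $\{U=t\}\cap\D$ is a union of smooth curves. Each end of such a curve tends to one of the two boundary points where $U=t$. A closed curve, a curve with both ends at the same point, or two different curves would enclose a region with $U=t$ on its boundary. This is impossible. So the level set is a single arc joining the two points. Along it $\im h$ is strictly monotone, and injectivity follows.

Modulo imaginary constants, the maps in the lemma form a compact subset of $C(\ol\D)$. Indeed, they are equicontinuous, and a uniform limit of $K$-quasiregular maps is $K$-quasiregular. All of them are injective, so the lower bound follows by compactness.
\end{proof}

Let $\A$ be admissible on $\D$. For $a\in\R^2$ write $u^a$ for the solution with boundary value $\ell_a$, and let $\Phi^a=(u^a,v^a)$ be the corresponding $\A$-pair. All conjugate functions are normalized to vanish at the boundary point $(1,0)$. For $a\neq0$ set
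\[
A^a(x)=D_\xi\A(x,\nabla u^a(x)),\qquad N_a=\begin{pmatrix}1&0\\0&1/\omega(|a|)\end{pmatrix}.
\]
For $b\in\R^2$, let $\Psi^{a,b}$ be the $A^a$-pair whose first component has boundary value $\ell_b$. It is linear in $b$.

By Proposition \ref{prop:grad}, the matrix $A^a/\omega(|a|)$ is continuous on $\ol\D$ and has ellipticity bounds independent of $a$. Solutions of the linear equation with smooth boundary values are continuous up to the boundary \cite[Chapter 8]{GT}. Therefore:
\begin{equation}\label{eq:Psi}
\text{for }|b|=1,\text{ Lemma \ref{lem:inj} applies to }N_a\Psi^{a,b},\text{ with }K\text{ independent of }a.
\end{equation}

\begin{lemma}\label{lem:family}
The family $\Phi^a$ has the following properties.
\begin{itemize}
\item[(i)] For $a\neq0$, the map $\Phi^a$ is injective on $\ol\D$ and belongs to $C^{1,\alpha}(\ol\D)$. The matrix $\Pi^a(y)=|a|^{-1}N_aD\Phi^a(y)$ satisfies $\|\Pi^a\|\leq C$ and $\det\Pi^a\geq c$.
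\item[(ii)] For $a\neq0$ and smooth $g,g'$, we have $\frac{d}{dt}\big|_{t=0}\langle\Lambda_\A(\ell_a+tg),g'\rangle=\langle\Lambda_{A^a}g,g'\rangle$.
\item[(iii)] The map $(a,y)\mapsto\Phi^a(y)$ is $C^1$ on $(\R^2\setminus\{0\})\times\D$. Its derivative with respect to $a$ in the direction $b$ is $\Psi^{a,b}(y)$.
\item[(iv)] For each $y\in\ol\D$, the map $a\mapsto\nabla u^a(y)$ is onto $\R^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). Since $p>1$, the integral $\int_0^1\omega(st)\,ds$ is comparable to $\omega(t)$. So \eqref{eq:ell} gives
\[
|\A(x,\xi)|\leq C\omega(|\xi|)|\xi|,\qquad\A(x,\xi)\cdot\xi\geq c\,\omega(|\xi|)|\xi|^2.
\]
We also have $\det D\Phi^a=\A(x,\nabla u^a)\cdot\nabla u^a$. The regularity and the bounds now follow from \eqref{eq:grad} and \eqref{eq:conj}. In particular $|a|^{-1}N_a\Phi^a$ is quasiregular, and Lemma \ref{lem:inj} shows that it is injective.

(ii). Let $u_t$ be the solution with boundary value $\ell_a+tg$. By Proposition \ref{prop:grad}, $\nabla u_t\to\nabla u^a$ uniformly as $t\to0$, and the limit has no zeros. Hence
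\[
A_t=\int_0^1D_\xi\A\big(x,(1-s)\nabla u^a+s\nabla u_t\big)\,ds\to A^a\quad\text{uniformly}.
\]
The quotient $w_t=(u_t-u^a)/t$ solves $\dive(A_t\nabla w_t)=0$ with boundary value $g$. By the energy estimate, it converges in $W^{1,2}(\D)$ to the solution of $\dive(A^a\nabla w)=0$ with the same boundary value. The difference quotient of the DN map is $\int A_t\nabla w_t\cdot\nabla g'$, and (ii) follows.

(iii). Take $g=\ell_b$ with $|b|=1$. Then $(\Phi^{a+tb}-\Phi^a)/t$ is an $A_t$-pair. Its differential converges in $L^2$ to that of $\Psi^{a,b}$, and the two maps agree at $(1,0)$. By \eqref{eq:two} these quotients are equicontinuous, so they converge uniformly to $\Psi^{a,b}$. The same argument shows that $a\mapsto\Psi^{a,b}$ is continuous into $C(\ol\D)$. The derivative of $\Phi^a(y)$ in $y$ is jointly continuous by Proposition \ref{prop:grad}. So all first partial derivatives exist and are continuous.

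(iv). The map $(a,y)\mapsto\nabla u^a(y)$ is continuous on $\R^2\times\ol\D$, and $|\nabla u^a(y)|\geq c|a|$. Thus the winding number of $a\mapsto\nabla u^a(y)$ along a circle $|a|=R$ does not depend on $y$. We compute it at $y=(1,0)$. There the second component of $\nabla u^a$ is $a_2$. When $a_2=0$, the first component is nonzero and has the sign of $a_1$, by the maximum principle. So $\nabla u^a(y)$ is never a negative multiple of $a$, and the winding number is one. Consequently, for every $y$, all values $\xi$ with $|\xi|<cR$ are attained. Let $R\to\infty$.
\end{proof}

Two-parameter families of quasiconformal solutions, and the recovery of a nonlinear Beltrami equation from such a family, were studied by Astala, Clop, Faraco and J\"a\"askel\"ainen \cite{ACFJ}. Parts (iii) and (iv) are in the same spirit. In our setting the family is known only on the boundary.

\subsection{Proofs of the main results}

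\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $\Omega=\D$ and use the index $j$ for the objects attached to $\A_j$.

\emph{Step 1: the two comparison maps.} Let $a\neq0$. By Lemma \ref{lem:family}(ii), the linear laws $A_1^a$ and $A_2^a$ have the same DN map. Theorem \ref{thm:lin} gives a quasiconformal map $F_a$ of $\ol\D$ onto itself, fixing the boundary, with $A_2^a=(F_a)_*A_1^a$. Then $\Psi_2^{a,b}\circ F_a$ is a normalized $A_1^a$-pair whose first component has boundary value $\ell_b$. Hence
\begin{equation}\label{eq:lin}
\Psi_1^{a,b}=\Psi_2^{a,b}\circ F_a\qquad\text{for all }b\in\R^2.
\end{equation}

Since $\Lambda_{\A_1}\ell_a=\Lambda_{\A_2}\ell_a$, the injective maps $\Phi_1^a$ and $\Phi_2^a$ agree on $\partial\D$. So they map $\D$ onto the same Jordan domain. Fix $x\in\D$, and define $Y(a)\in\D$ by
\begin{equation}\label{eq:Y}
\Phi_2^a(Y(a))=\Phi_1^a(x).
\end{equation}
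By Lemma \ref{lem:family}(i), (iii) and the implicit function theorem, $Y$ is $C^1$ on $\R^2\setminus\{0\}$.

\emph{Step 2: $Y$ is constant.} For $y,y'\in\D$ define a $2\times2$ matrix by
\[
M_a(y,y')\,b=N_a\big(\Psi_2^{a,b}(y)-\Psi_2^{a,b}(y')\big).
\]
Differentiating \eqref{eq:Y} in the direction $b$ and using \eqref{eq:lin}, we get
\[
D\Phi_2^a(Y)\,DY(a)\,b=\Psi_1^{a,b}(x)-\Psi_2^{a,b}(Y)=\Psi_2^{a,b}(F_a(x))-\Psi_2^{a,b}(Y).
\]
After multiplication by $N_a$ this reads
\begin{equation}\label{eq:key}
|a|\,DY(a)=\Pi_2^a(Y(a))^{-1}\,M_a\big(F_a(x),Y(a)\big).
\end{equation}

By \eqref{eq:Psi} and \eqref{eq:two}, for $y\neq y'$ both singular values of $M_a(y,y')$ lie between $\vartheta(|y-y'|)$ and $C|y-y'|^\beta$. Here $\vartheta$, $C$ and $\beta$ do not depend on $a$. This has three consequences.
\begin{itemize}
\item The matrices $M_a(y,y')$ are uniformly bounded.
\item The function $\det M_a(y,y')$ is continuous and has no zeros on the connected set $\{a\neq0,\ y\neq y'\}$. So it has one sign there, and it vanishes for $y=y'$.
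\item If $\|M_a(y,y')\|\geq\varepsilon$, then $|y-y'|\geq(\varepsilon/C)^{1/\beta}$. Therefore $|\det M_a(y,y')|\geq\vartheta\big((\varepsilon/C)^{1/\beta}\big)^2$.
\end{itemize}
The matrix $\Pi_2^a$ has positive determinant, and it and its inverse are uniformly bounded. So \eqref{eq:key} shows that $Y$ satisfies (i)--(iii) of Lemma \ref{lem:liou}. As $Y$ takes its values in $\D$, it is constant.

\emph{Step 3: identification of the laws.} By Step 2, the homeomorphism
\[
F=(\Phi_2^a)^{-1}\circ\Phi_1^a\colon\ol\D\to\ol\D
\]
is the same for all $a\neq0$. It fixes the boundary. In $\D$ we have $DF=(D\Phi_2^a\circ F)^{-1}D\Phi_1^a$. This matrix is bounded, with determinant bounded below by a positive constant. So $F$ is Lipschitz, and the same formula then gives $F\in C^{1,\alpha}(\ol\D)$. The same holds for $F^{-1}$. If the laws are smooth for $\xi\neq0$, then the $\Phi_j^a$ are smooth on $\ol\D$ by \eqref{eq:grad} and Schauder theory, and so is $F$.

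Differentiate $\Phi_1^a=\Phi_2^a\circ F$ at a point $x$, and put $\xi=\nabla u_2^a(F(x))$. The first components give $\nabla u_1^a(x)=DF(x)^T\xi$. The second components, with \eqref{eq:J}, give
\[
\J\A_1(x,DF^T\xi)=DF^T\J\A_2(F(x),\xi)=(\det DF)\,\J\,DF^{-1}\A_2(F(x),\xi).
\]
That is, $\A_2(F(x),\xi)=(F_*\A_1)(F(x),\xi)$. By Lemma \ref{lem:family}(iv), every $\xi\neq0$ arises from some $a\neq0$. Both sides vanish for $\xi=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:special}]
Let $F$ be given by Theorem \ref{thm:main}.

(i). The identity $\A_2=F_*\A_1$ shows that $DF\,DF^T\xi$ is parallel to $\xi$ for every $\xi$. So $DF\,DF^T$ is scalar. Since $\det DF>0$, the map $F$ is holomorphic. It is the identity on $\partial\Omega$, and hence in $\Omega$.

(ii). The law $F_*\A_1$ is the one attached to the metric $g=F_*g_1$. Taking the scalar product with $\xi$, we get $\sqrt{\det g}\,|\xi|_g^p=\sqrt{\det g_2}\,|\xi|_{g_2}^p$ for all $\xi$. Thus $g_2=\rho g$ with $\rho^{1-p/2}=1$. As $p\neq2$, we conclude that $\rho=1$.
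\end{proof}

\section{Non-uniqueness for bounded boundary values}\label{sec:ex}

If $a$ is confined to a bounded set, the Liouville theorem is lost. The following construction shows that the change of variables can then really depend on the solution.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Fix a real function $s_0\in C_0^\infty(\Omega)$, $s_0\not\equiv0$. Choose $\rho>0$ so that the closed $\rho$-neighbourhood $\Sigma$ of its support lies in $\Omega$. By interior estimates there is $R>0$ such that $|h'|,|h''|\leq R$ on $\Sigma$ for every holomorphic $h$ in $\Omega$ with $|\re h|\leq L$. Put $s=\varepsilon s_0$, where $\varepsilon>0$ is small in terms of $s_0$, $\rho$ and $R$.

\emph{The law.} For each $x$, the map
\begin{equation}\label{eq:xi}
q\mapsto\xi=q+\tfrac12(q_1^2-q_2^2)\nabla s(x)
\end{equation}
is a diffeomorphism of $\{|q|<4R\}$ onto a set containing $\{|\xi|\leq3R\}$. It maps $\{|q|\leq R\}$ into $\{|\xi|<2R\}$. For $|\xi|\leq3R$ define
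\[
W_0(x,\xi)=\tfrac12|q|^2+\tfrac13\big(q_1^3\,\partial_1s-q_2^3\,\partial_2s\big).
\]
For fixed $x$ we have $d\xi=dq+(q_1\,dq_1-q_2\,dq_2)\nabla s$, and therefore
\[
(q+q_1q_2\J\nabla s)\cdot d\xi=q\cdot dq+\partial_1s\,q_1^2\,dq_1-\partial_2s\,q_2^2\,dq_2=dW_0.
\]
Hence
\begin{equation}\label{eq:law}
\nabla_\xi W_0=q+q_1q_2\J\nabla s.
\end{equation}
Take $\eta\in C_0^\infty(\{|\xi|<3R\})$ equal to $1$ for $|\xi|\leq2R$, and set
\[
W=\tfrac12|\xi|^2+\eta(\xi)\big(W_0-\tfrac12|\xi|^2\big),\qquad\A=\nabla_\xi W.
\]
The second term in $W$ is $O(\varepsilon)$ in $C^3$, and $\A(x,0)=0$. So $\A$ is smooth and admissible with $p=2$. It equals $\xi$ for $x$ outside the support of $s$. Inverting \eqref{eq:xi} to second order gives
\[
W=\tfrac12|\xi|^2-\tfrac16\re\big[(\partial_1s-i\partial_2s)(\xi_1+i\xi_2)^3\big]+O(|\xi|^4).
\]
The cubic term is nonzero wherever $\nabla s\neq0$. A change of variables preserves linearity in $\xi$, so (ii) follows.

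\emph{The solutions.} Let $f$ be smooth with $|f|\leq L$ on $\partial\Omega$. Let $h$ be holomorphic in $\Omega$ with $\re h=f$ on $\partial\Omega$. For $z$ in the support of $s$, the equation
\[
Z=z+s(z)h'(Z)
\]
has a unique solution with $|Z-z|\leq\rho$, by the contraction principle. Put $Z=z$ elsewhere. By the implicit function theorem, $Z$ is smooth in $\Omega$. Define
\[
H=h'(Z),\qquad\Phi=u+iv=h(Z)-\tfrac12sH^2.
\]
Since $dZ=dz+H\,ds+s\,dH$, the terms containing $dH$ cancel, and
\[
d\Phi=H\,dz+\tfrac12H^2\,ds.
\]
Write $H=q_1-iq_2$. The real and imaginary parts of this identity are
\[
\nabla u=q+\tfrac12(q_1^2-q_2^2)\nabla s,\qquad\nabla v=\J\big(q+q_1q_2\J\nabla s\big).
\]
On the support of $s$ we have $|q|\leq R$, so \eqref{eq:xi} and \eqref{eq:law} give $\nabla v=\J\A(x,\nabla u)$. Outside the support, $\Phi=h$ and the same equation is the Cauchy--Riemann system. Thus $u$ solves \eqref{eq:main} and equals $\re h$ near $\partial\Omega$. This proves (i).
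\end{proof}

\section{Concluding remarks}\label{sec:rem}

In the disc, the proof of Theorem \ref{thm:main} uses only the values and the first derivative of $\Lambda_\A$ at the linear functions $\ell_a$, $a\neq0$. Theorem \ref{thm:example} shows that $a$ cannot be restricted to a bounded set. For laws that are homogeneous in $\xi$, small data are of course enough, by scaling.

The Lipschitz condition \eqref{eq:lip} serves to prove Proposition \ref{prop:grad}, which makes $Y$ differentiable and controls the first factor in \eqref{eq:key}. For laws that are only measurable in $x$, the maps $\Phi^a$ need not be bi-Lipschitz, and we do not know whether the theorem remains true. Our argument also leaves open multiply connected domains, laws that depend on $u$, and laws with unbounded ellipticity ratio, such as that of the minimal surface equation. It gives no information in higher dimensions.

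\begin{thebibliography}{99}

\bibitem{AM}
G.~Alessandrini and R.~Magnanini.
\newblock Elliptic equations in divergence form, geometric critical points of solutions, and Stekloff eigenfunctions.
\newblock {\em SIAM J. Math. Anal.}, 25:1259--1268, 1994.

\bibitem{AN}
G.~Alessandrini and V.~Nesi.
\newblock Univalent $\sigma$-harmonic mappings.
\newblock {\em Arch. Ration. Mech. Anal.}, 158:155--171, 2001.

\bibitem{AS}
G.~Alessandrini and M.~Sigalotti.
\newblock Geometric properties of solutions to the anisotropic $p$-Laplace equation in dimension two.
\newblock {\em Ann. Acad. Sci. Fenn. Math.}, 26:249--266, 2001.

\bibitem{ACFJ}
K.~Astala, A.~Clop, D.~Faraco, and J.~J\"a\"askel\"ainen.
\newblock Manifolds of quasiconformal mappings and the nonlinear Beltrami equation.
\newblock {\em J. Anal. Math.}, 139:207--238, 2019.

\bibitem{AIM}
K.~Astala, T.~Iwaniec, and G.~Martin.
\newblock {\em Elliptic partial differential equations and quasiconformal mappings in the plane}.
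\newblock Princeton University Press, 2009.

\bibitem{ALP}
K.~Astala, M.~Lassas, and L.~P\"aiv\"arinta.
\newblock Calder\'on's inverse problem for anisotropic conductivity in the plane.
\newblock {\em Comm. Partial Differential Equations}, 30:207--224, 2005.

\bibitem{AP}
K.~Astala and L.~P\"aiv\"arinta.
\newblock Calder\'on's inverse conductivity problem in the plane.
\newblock {\em Ann. of Math. (2)}, 163:265--299, 2006.

\bibitem{BN}
L.~Bers and L.~Nirenberg.
\newblock On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications.
\newblock In {\em Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954)}, pages 111--140. Cremonese, Rome, 1955.

\bibitem{Boj}
B.~V. Bojarski.
\newblock Generalized solutions of a system of differential equations of first order and of elliptic type with discontinuous coefficients.
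\newblock {\em Mat. Sb. N.S.}, 43(85):451--503, 1957.

\bibitem{Cal}
A.~P. Calder\'on.
\newblock On an inverse boundary value problem.
\newblock In {\em Seminar on Numerical Analysis and its Applications to Continuum Physics}, pages 65--73. Soc. Brasil. Mat., Rio de Janeiro, 1980.

\bibitem{Cam}
S.~Campanato.
\newblock Un risultato relativo ad equazioni ellittiche del secondo ordine di tipo non variazionale.
\newblock {\em Ann. Scuola Norm. Sup. Pisa (3)}, 21:701--707, 1967.

\bibitem{CF}
C.~I. C\^arstea and A.~Feizmohammadi.
\newblock Two uniqueness results in the inverse boundary value problem for the weighted $p$-Laplace equation.
\newblock arXiv preprint, 2024.

\bibitem{CFKKU}
C.~I. C\^arstea, A.~Feizmohammadi, Y.~Kian, K.~Krupchyk, and G.~Uhlmann.
\newblock The Calder\'on inverse problem for isotropic quasilinear conductivities.
\newblock {\em Adv. Math.}, 391:107956, 2021.

\bibitem{GT}
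D.~Gilbarg and N.~S. Trudinger.
\newblock {\em Elliptic partial differential equations of second order}.
\newblock Springer, second edition, 1983.

\bibitem{GK}
C.-Y. Guo and M.~Kar.
\newblock Quantitative uniqueness estimates for $p$-Laplace type equations in the plane.
\newblock arXiv preprint, December 2015.

\bibitem{GKS}
C.-Y. Guo, M.~Kar, and M.~Salo.
\newblock Inverse problems for $p$-Laplace type equations under monotonicity assumptions.
\newblock {\em Rend. Istit. Mat. Univ. Trieste}, 48:79--99, 2016.

\bibitem{HS}
D.~Hervas and Z.~Sun.
\newblock An inverse boundary value problem for quasilinear elliptic equations.
\newblock {\em Comm. Partial Differential Equations}, 27:2449--2490, 2002.

\bibitem{Isa}
V.~Isakov.
\newblock On uniqueness in inverse problems for semilinear parabolic equations.
\newblock {\em Arch. Rational Mech. Anal.}, 124:1--12, 1993.

\bibitem{KN}
H.~Kang and G.~Nakamura.
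\newblock Identification of nonlinearity in a conductivity equation via the Dirichlet-to-Neumann map.
\newblock {\em Inverse Problems}, 18:1079--1088, 2002.

\bibitem{LW}
T.~Liimatainen and R.~Wu.
\newblock Calder\'on problem for the quasilinear conductivity equation in dimension 2.
\newblock arXiv preprint, 2023.

\bibitem{Nac}
A.~I. Nachman.
\newblock Global uniqueness for a two-dimensional inverse boundary value problem.
\newblock {\em Ann. of Math. (2)}, 143:71--96, 1996.

\bibitem{SZ}
M.~Salo and X.~Zhong.
\newblock An inverse problem for the $p$-Laplacian: boundary determination.
\newblock {\em SIAM J. Math. Anal.}, 44:2474--2495, 2012.

\bibitem{Sun}
Z.~Sun.
\newblock Conjectures in inverse boundary value problems for quasilinear elliptic equations.
\newblock {\em Cubo}, 7(3):65--73, 2005.

\bibitem{SU}
Z.~Sun and G.~Uhlmann.
\newblock Inverse problems in quasilinear anisotropic media.
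\newblock {\em Amer. J. Math.}, 119:771--797, 1997.

\bibitem{Syl}
J.~Sylvester.
\newblock An anisotropic inverse boundary value problem.
\newblock {\em Comm. Pure Appl. Math.}, 43:201--232, 1990.

\end{thebibliography}

\end{document}
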